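\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newcounter{theoremintro}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{thmintro}[theoremintro]{Theorem}
\newtheorem{corintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{quesintro}[theoremintro]{Question}
\newtheorem{df}[lma]{Definition}
\newtheorem{rem}[lma]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Ad}{\mathrm{Ad}}

\title[Pureness of crossed products by exact groups]{Pureness of crossed products of $\mathcal{Z}$-stable $C^*$-algebras by exact groups}
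\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the reduced crossed product of a separable, nuclear, $\cZ$-stable $C^*$-algebra by any action of a countable exact group is pure: its Cuntz semigroup is almost unperforated and almost divisible. Neither the group nor the action needs to be amenable, and nothing is assumed about ideals, traces or outerness. For separable $\Oi$-stable coefficient algebras, nuclear or not, the crossed product is purely infinite. Both statements fail for some non-exact groups, and they fail for full crossed products by every nonamenable group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Absorption of the Jiang--Su algebra $\cZ$ is the regularity condition on which the classification of simple nuclear $C^*$-algebras rests. Its counterpart in the Cuntz semigroup is Winter's notion of \emph{pureness} \cite{W}, which combines almost unperforation and almost divisibility. Every $\cZ$-stable $C^*$-algebra is pure, and the converse has recently been proved for simple, separable, nuclear algebras \cite{EHSSTW}. Without nuclearity the two conditions differ: $C^*_r(\mathbb{F}_\infty)$ is pure but not $\cZ$-stable.

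This paper is about the regularity of crossed products. Gardella, Geffen, Naryshkin and Vaccaro \cite[Theorem~B]{GGNV} considered outer actions of countable amenable groups on simple, separable, unital, stably finite, nuclear, $\cZ$-stable algebras. They proved that the crossed product is $\cZ$-stable if the action has the McDuff property with respect to invariant traces. A preprint of OpenAI \cite{OAI}, building on work of Szab\'o and Wouters \cite{SW}, removed this condition and outerness by proving the unital, stably finite case of Szab\'o's conjecture on equivariant $\cZ$-stability \cite[Conjecture~A]{Sz}. Gardella \cite{G} then treated all amenable actions of countable groups on simple, separable, unital, nuclear, $\cZ$-stable algebras.

These results rely on approximately invariant central sequences, which need not exist for nonamenable actions \cite{GL}. The conclusion fails as well. For instance, the reduced crossed product of the Bernoulli shift of $\mathbb{F}_2$ on $\cZ$ is not $\cZ$-stable, since it generates a II$_1$ factor without property Gamma. The problem therefore takes the following form.

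\begin{quesintro}
Let a countable group $G$ act on a separable, nuclear, $\cZ$-stable $C^*$-algebra $A$. Is $A\rtimes_r G$ pure?
\end{quesintro}

Our main result answers this for all exact groups. This class contains the amenable, the linear and the hyperbolic groups.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{thmB}
Let $G$ be a countable, discrete, exact group, and let $A$ be a separable, nuclear, $\cZ$-stable $C^*$-algebra. Then $A\rtimes_r G$ is pure for every action of $G$ on $A$.
\end{thmintro}

Neither $A$ nor the crossed product is assumed to be simple. The next corollary contains the $\cZ$-stability assertion of \cite[Theorem~B]{GGNV}, without the McDuff hypothesis. For nuclear $A$, it also extends the comparison statement about crossed products in \cite[Theorem~C]{GGNV} to exact groups.

\begin{corintro}\label{corC}
Adopt the assumptions of Theorem~\ref{thmB} and set $B=A\rtimes_rG$.
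\begin{enumerate}
\item If $a,b\in (B\otimes\mathcal{K})_+$ and $0<\gamma<1$ satisfy $d_\tau(a)\le\gamma d_\tau(b)$ for all lower semicontinuous traces $\tau$ on $B$, then $a\precsim b$. When $a,b\in A\otimes\mathcal{K}$, it suffices to test the invariant lower semicontinuous traces on $A$.
\item Every simple, nuclear quotient of $B$ is $\cZ$-stable.
\end{enumerate}
\end{corintro}

One step of the proof is the following theorem. For results on pure infiniteness under dynamical hypotheses, see \cite{KS,GGKNV}.

\begin{thmintro}[Theorem~\ref{thm:pi}]\label{thmD}
Let a countable, discrete, exact group $G$ act on a separable, $\Oi$-stable $C^*$-algebra $A$. Then $A\rtimes_rG$ is purely infinite.
\end{thmintro}

Exactness cannot be omitted from Theorems~\ref{thmB} and~\ref{thmD}, and their analogues for full crossed products hold only for amenable groups (Proposition~\ref{prop:sharp}). We do not know whether \emph{every} non-exact group admits a counterexample, or whether nuclearity of $A$ is needed in Theorem~\ref{thmB}.

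The proof replaces invariant central sequences by central semicircular elements whose translates form a semicircular system. Compression by the associated creation operators is a Fourier multiplier on the crossed product. We show that exactness of $G$ prevents such multipliers from losing ideals, whatever the isotropy. This allows us to compare and divide positive elements by free probability. The semicircular system is first constructed up to a tracially null error. We then modify it so that the error lies in an $\Oi$-stable ideal, where Theorem~\ref{thmD} applies.

Several ingredients come from earlier work. Central limit theorems for commuting orbit algebras, uniform over extreme traces, are the main tool of \cite{OAI,G}, where the limit is Gaussian. We obtain a free limit from random tensor words, as in \cite{Sp,ES}. Operator-valued semicircular systems were developed by Shlyakhtenko \cite{Sh}. The use of semicircular elements to turn tracial inequalities into comparison goes back to Haagerup \cite{H}. Our handling of isometries whose real parts lie in a given algebra, and of their tensor products, follows Ozawa \cite{Oz}.

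Section~\ref{S.prel} fixes notation. Section~\ref{S.ideals} contains the result on ideals, and Section~\ref{S.pi} derives Theorem~\ref{thmD} from it. In Section~\ref{S.model} we prove pureness in the presence of a semicircular system, and in Section~\ref{S.exist} we construct such systems. Section~\ref{S.main} completes the proof of Theorem~\ref{thmB} and gives the counterexamples.

\section{Preliminaries}\label{S.prel}

Throughout, $G$ is a countable discrete group with unit $e$, and $(K_n)$ is an increasing sequence of finite sets containing $e$ with union $G$. All actions of $G$ are denoted by $\alpha$, and the canonical unitaries of a crossed product by $u_g$. The symbol $\otimes$ stands for the minimal tensor product. We fix a free ultrafilter $\cU$ on $\N$ and write $B_\cU$ for the norm ultrapower of $B$. We refer to \cite{BO} for exactness and amenable actions.

\subsection{Pureness and traces}

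The following terminology is adapted from \cite{BV}.

\begin{df}\label{df:pure}
A homomorphism $\varphi\colon B\to C$ is \emph{pure} if the induced map on Cuntz semigroups satisfies the following for all $k\ge1$ and $x',x,y\in\Cu(B)$.
\begin{enumerate}
\item If $(k+1)x\le ky$, then $\varphi(x)\le\varphi(y)$.
\item If $x'\ll x$, then there is $z\in\Cu(C)$ with $kz\le\varphi(x)$ and $\varphi(x')\le(k+1)z$.
\end{enumerate}
A $C^*$-algebra is \emph{pure} if its identity map is pure.
\end{df}

A $C^*$-algebra is \emph{purely infinite} if $b\oplus b\precsim b$ for each of its positive elements $b$. Then $2x=x$ holds throughout its Cuntz semigroup, so it is pure.

\begin{lma}\label{lma:transfer}
A homomorphism $\varphi\colon B\to C$ is pure if its composition with $C\to C_\cU$ is pure. An inductive limit of a sequence with pure connecting maps is pure.
\end{lma}
\begin{proof}
The map $\Cu(C)\to\Cu(C_\cU)$ is an order embedding, which gives (1). For (2), take $x'\ll x''\ll x$ and a solution $z\in\Cu(C_\cU)$ for $x''\ll x$. There are a positive matrix $c=(c_n)_n$ over $C_\cU$ and $\delta>0$ with $[c]\le z$ and $\varphi(x')\ll(k+1)[(c-2\delta)_+]$. Then $[(c_n-\delta)_+]$ is a solution for $x'\ll x$, for $\cU$-many $n$. The second assertion follows from continuity of $\Cu$, which moves the hypotheses of (1) and (2) to a finite stage after an arbitrarily small cut-down.
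\end{proof}

We need two results from the literature. In the second, traces take values in $[0,\infty]$ and need not be densely finite.

\begin{thm}[\cite{PTV}]\label{thm:PTV}
Let $I$ be an ideal in a $C^*$-algebra $C$. Then $C$ is pure if and only if $I$ and $C/I$ are pure.
\end{thm}

\begin{thm}[\cite{R1}]\label{thm:CP}
Let $c,d\in C_+$ satisfy $\tau(c)\le\tau(d)$ for all lower semicontinuous traces $\tau$ on $C$, and let $\delta>0$. Then there are $x_k\in C$ with $\sum_kx_k^*x_k=(c-\delta)_+$ and $\sum_kx_kx_k^*\le d$, both series converging in norm.
\end{thm}

\subsection{Central sequence algebras}

For a separable $G$-algebra $A$, we let $F(A)=(A_\cU\cap A')/\mathrm{Ann}(A,A_\cU)$ be Kirchberg's central sequence algebra \cite{K}. It is a unital $G$-algebra. It admits a unital homomorphism from $\cZ$, respectively $\Oi$, exactly when $A$ absorbs that algebra.

\begin{lma}\label{lma:F}
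Set $F=F(A)$, and let $D,D'\subseteq F$ be separable, unital, invariant subalgebras.
\begin{enumerate}
\item If $G$ is exact, the diagonal embedding $A\rtimes_rG\to(A\rtimes_rG)_\cU$ factors through $(A\otimes_{\max}D)\rtimes_rG$.
\item Every separable, unital, invariant subalgebra of $F_\cU$ admits a unital equivariant homomorphism into $F$.
\item There is a unital equivariant homomorphism $\varphi\colon D'\to F$ whose range commutes with $D$. If $A$ is nuclear and $P\subseteq D'$ is exact, we can also arrange that $x\otimes y\mapsto x\varphi(y)$ is continuous on $D\otimes P$.
\end{enumerate}
\end{lma}
\begin{proof}
Multiplication gives an equivariant map $A\otimes_{\max}D\to A_\cU$. By exactness of $G$, the inclusion $\ell^\infty(A)\rtimes_rG\subseteq\ell^\infty(A\rtimes_rG)$ induces a map $A_\cU\rtimes_rG\to(A\rtimes_rG)_\cU$. This proves (1). Part (2) is the usual diagonal argument.

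For (3), lift $D$ and $D'$ to separable subalgebras of $A_\cU\cap A'$. Embed the first lift in $(A_\cU)_\cU$ by applying $A\to A_\cU$ in each coordinate, and the second as constant sequences. The two copies commute. If $A$ is nuclear, multiplication is continuous on $A\otimes P$, and exactness of $P$ gives
\[A_\cU\otimes P\subseteq(A\otimes P)_\cU\to(A_\cU)_\cU.\]
Using exactness of $P$ again, this descends modulo annihilators to a map on $D\otimes P$. A diagonal argument in the inner variable returns to $A_\cU$ and keeps $D$ fixed.
\end{proof}

By (2), a countable system of norm relations on bounded elements of $F$ and their translates can be solved exactly once it can be solved approximately. By (3), every separable configuration in $F$ has infinitely many \emph{independent copies}, meaning copies that generate commuting invariant subalgebras.

\subsection{Semicircular systems}

Let $\ell_1,\ell_2,\dots$ be the canonical generators of $\Oi$, set $s_i=\ell_i+\ell_i^*$, and let $\cS=C^*(1,s_1,s_2,\dots)$. The algebras $\cS$ and $C^*_r(\mathbb{F}_\infty)$ embed unitally in each other. Hence there are unital embeddings
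\[\cZ\to\cS\to\cZ_\cU.\]
The first comes from \cite[Section~6.3]{R2}, and the second from \cite[Theorem~3]{Oz} and \cite[Theorem~2.6]{R3}. For finitely many elements $x_k$ of any $C^*$-algebra,
\begin{equation}\label{eq:row}
\Big\|\sum_kx_k\otimes s_k-\sum_kx_k\otimes\ell_k\Big\|^2=\Big\|\sum_kx_kx_k^*\Big\|.
\end{equation}

\begin{df}
Let $\Omega$ be the compact space of positive definite kernels $G\times G\to[0,1]$ that are constant on the diagonal, and let $\kappa(g,h)\in C(\Omega)$ be the coordinate functions. Let $\cT$ be the universal unital $C^*$-algebra generated by a central unital copy of $C(\Omega)$ and elements $\ell_{i,g}$, for $i\in\N$ and $g\in G$, subject to
\[\ell_{i,g}^*\ell_{j,h}=\delta_{ij}\,\kappa(g,h).\]
The group $G$ acts by left translation of the group variables. Set $s_{i,g}=\ell_{i,g}+\ell_{i,g}^*$, and let $\cM\subseteq\cT$ be generated by $C(\Omega)$ and the $s_{i,g}$. We define $\cM_1\subseteq\cT_1$ in the same way from the space $\Omega_1\subseteq\Omega$ of kernels with diagonal $1$. We abbreviate $\ell_{i,e}$ and $s_{i,e}$ to $\ell_i$ and $s_i$.
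\end{df}

The algebra $\cT$ is a Toeplitz--Pimsner algebra over $C(\Omega)$. It is therefore nuclear, and $\cM$ is exact. Each $k\in\Omega_1$ gives a Fock representation of $\cT_1$. Its vacuum state $\tau_k$ satisfies
\begin{equation}\label{eq:wick}
\tau_k(s_{i_1,g_1}\cdots s_{i_p,g_p})=\sum_{\pi}\prod_{\{a,b\}\in\pi}\delta_{i_ai_b}\,k(g_a,g_b),
\end{equation}
where $\pi$ runs over the noncrossing pairings of $\{1,\dots,p\}$.

\section{Ideals in crossed products by exact groups}\label{S.ideals}

If $G$ is exact, a positive element of $A\rtimes_rG$ lies in the ideal generated by its expectation onto $A$. We need the analogous statement for the expectation onto a measurable field of subgroups. Such a field is described by commuting projections $p_g$, for $g\in G$, that satisfy
\begin{equation}\label{eq:p}
p_e=1,\qquad p_gp_h\le p_{gh^{-1}},\qquad u_hp_gu_h^*=p_{hgh^{-1}}.
\end{equation}

\begin{prop}\label{prop:noghost}
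Let $G$ be exact, let $A$ be a separable $G$-algebra, and let $\pi$ be a nondegenerate representation of $A\rtimes_rG$ on a separable Hilbert space $H$. Let $p_g$ be central projections of $\pi(A)''$ satisfying \eqref{eq:p}. Then $E(au_g)=\pi(a)p_gu_g$ defines a completely positive map $E\colon A\rtimes_rG\to\mathcal{B}(H)$. If $b\ge0$ and $E(b)=0$, then $\pi(b)=0$.
\end{prop}
\begin{proof}
Choose a compact, metrizable, amenable $G$-space $Y$. Extend $\pi$ to a representation $\tilde\pi$ of $(A\otimes C(Y))\rtimes_rG$ on a space $\tilde H\supseteq H$ with $\tilde H=\overline{C(Y)H}$. Since $H$ is cyclic for $\tilde\pi(A)'$, restriction to $H$ is an equivariant isomorphism $\tilde\pi(A)''\to\pi(A)''$. We may thus regard the $p_g$ as projections on $\tilde H$.

Let $Z$ be the abelian von Neumann algebra generated by $C(Y)$ and the $p_g$. It commutes with $A$, and $G$ acts on it by $\alpha_g=\Ad(u_g)$. By \eqref{eq:p}, the subalgebra
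\[Z_0=Z\cap\{p_gu_g\colon g\in G\}'\]
is invariant and contains all the $p_g$. Write $Z_0=L^\infty(X,\nu)$. After averaging its translates with suitable weights, we may assume that the probability measure $\nu$ has bounded Radon--Nikodym derivatives $\rho_h$, where $\nu\circ\alpha_h=\nu(\rho_h\,\cdot\,)$. For almost every $x$, the set $H_x=\{g\colon p_g(x)=1\}$ is a subgroup. Set
\[\mathcal{D}=\{f\in\ell^\infty(G,Z_0)\colon p_{gh^{-1}}(f_g-f_h)=0\text{ for all }g,h\in G\}.\]
This is the $L^\infty$-algebra of the space of pairs $(x,H_xg)$, equipped with $\nu$ times counting measure. Enumerate $G$, and let $r_g$ be the product of the projections $1-p_{gh^{-1}}$ over all $h$ preceding $g$. Then $\Sigma(f)=\sum_gr_gf_g$ is the sum of $f$ over the cosets.

\emph{Almost invariant densities.} Let $G$ act on $\ell^\infty(G,Z)$ by $(\beta_hf)_g=\alpha_h(f_{h^{-1}g})$. Amenability of $Y$ provides an equivariant, unital, positive, $Z$-linear map $m\colon\ell^\infty(G,Z)\to Z$. For $f\in\mathcal{D}$ we have $p_h\beta_hf=p_hf$, and hence $p_h\alpha_h(m(f))=p_hm(f)$. Thus $m(\mathcal{D})\subseteq Z_0$.

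The state $\omega=\nu\circ m$ on $\mathcal{D}$ extends $\nu$ and satisfies $\omega\circ\beta_h=\omega(\rho_h\,\cdot\,)$. Approximate $\omega$ by normal states and take convex combinations, as in Day's argument, so that these two conditions hold asymptotically in norm. Normalizing the densities over each point of $X$, we obtain $\mu_n\in\mathcal{D}_+$ with
\begin{equation}\label{eq:day}
\Sigma(\mu_n)=1\quad\text{and}\quad\Sigma(|\beta_h\mu_n-\mu_n|)\to0\text{ in measure, for all }h\in G.
\end{equation}

\emph{The induced representation.} The kernel $(g,h)\mapsto p_{gh^{-1}}$ is positive definite. Hence there are isometries $V_g\colon\tilde H\to\mathcal{L}$, whose ranges span a Hilbert space $\mathcal{L}$, with $V_g^*V_h=p_{gh^{-1}}$. The formulas
\[\sigma(x)V_g=V_g\tilde\pi(x)\quad(x\in A\otimes C(Y)),\qquad\sigma(u_h)V_g=V_{hg}u_h\]
define a covariant representation. It integrates to the reduced crossed product because $Y$ is amenable. On $A\rtimes_rG$, the map $\tilde E=V_g^*\sigma(\cdot)V_g$ does not depend on $g$, and it sends $au_h$ to $\tilde\pi(a)p_hu_h$. Its values commute with $Z_0$ and leave $H$ invariant. Restricting them to $H$ gives $E$.

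For $\mu\in\mathcal{D}_+$ with $\Sigma(\mu)=1$, consider the isometry $W_\mu=\sum_gV_gr_g\mu_g^{1/2}$. It intertwines the two representations of $A$ and does not depend on the choice of coset representatives. Therefore $\sigma(u_h)W_\mu=W_{\beta_h\mu}u_h$. Moreover, $|W_\mu-W_{\mu'}|^2\le\Sigma(|\mu-\mu'|)$. By \eqref{eq:day}, it follows that $W_{\mu_n}^*\sigma(b)W_{\mu_n}\to\tilde\pi(b)$ strongly for all $b\in A\rtimes_rG$.

Now let $b\ge0$ satisfy $E(b)=0$. Then $\tilde E(b)$ vanishes on $Z_0H$, so $\sigma(b)$ vanishes on $V_gZ_0H$ for every $g$. Hence $\sigma(b)W_{\mu_n}H=0$ for all $n$, and $\pi(b)=0$.
\end{proof}

\begin{rem}\label{rem:kernel}
Let $k$ be a positive definite kernel on $G$ with values in the centre of $\pi(A)''$, such that $k(g,g)=1$ and $u_lk(g,h)u_l^*=k(lg,lh)$. Then the projections
\[p_g=\bigwedge_{h\in G}1_{\{1\}}(k(h,gh))\]
satisfy \eqref{eq:p}. Indeed, $k$ is pointwise the Gram matrix of unit vectors $\zeta_h$, and $p_g$ is the event that $\zeta_{gh}=\zeta_h$ for all $h$.
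\end{rem}

\begin{cor}\label{cor:isom}
Let $G$ be exact, let $A$ be a separable $G$-algebra, and let $t_j\in M(A)$ be isometries with $\|[t_j,a]\|\to0$ for all $a\in A$. Then every positive $b\in A\rtimes_rG$ belongs to the ideal generated by $\{t_j^*bt_j\colon j\in\N\}$.
\end{cor}
\begin{proof}
Let $\pi$ be a nondegenerate representation on a separable space whose kernel is this ideal. The weak limits $k(g,h)=\lim_{j\to\cU}\pi(\alpha_g(t_j)^*\alpha_h(t_j))$ form a kernel as in Remark~\ref{rem:kernel}. Let $E$ be the associated map.

Consider the maps $x\mapsto\pi(z^*xz)$, where $z=t_{j_1}\alpha_{h_2}(t_{j_2})\cdots\alpha_{h_r}(t_{j_r})$. They vanish at $b$, and so does every map in their point-weakly closed convex hull $\mathcal{C}$. Taking limits in $j_r,\dots,j_1$, in this order, shows that $\mathcal{C}$ contains
\[au_g\mapsto\pi(a)\,k(e,g)k(h_2,gh_2)\cdots k(h_r,gh_r)\,u_g.\]
The multipliers $\prod_{h\in K_n}\big(\frac12(k(h,gh)+k(h,gh)^2)\big)^n$ are convex combinations of such products, and they converge strongly to $p_g$. Thus $E\in\mathcal{C}$, and $\pi(b)=0$ by Proposition~\ref{prop:noghost}.
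\end{proof}

\section{Pure infiniteness for \texorpdfstring{$\Oi$}{O-infinity}-stable coefficients}\label{S.pi}

We first find isometries whose orbits are mutually orthogonal and have the same Gram matrix.

\begin{lma}\label{lma:orbits}
Let $A$ be a separable, $\Oi$-stable $G$-algebra. Then there are isometries $v_0,v_1,\dots\in F(A)$ with $v_i^*\alpha_g(v_j)=\delta_{ij}\,v_0^*\alpha_g(v_0)$ for all $i,j\ge0$ and $g\in G$.
\end{lma}
\begin{proof}
It suffices to solve the relations approximately, for $i,j\le n$ and for $g$ in a finite symmetric set $K\ni e$. Take independent copies $(x_g,y_g)_{g\in K}$ of a pair of isometries with orthogonal ranges. Set $a_0=\prod_gx_g$ and $a_1=\prod_g\alpha_g^{-1}(y_g)$. Then $a_0^*\alpha_g(a_1)=0=a_1^*\alpha_g(a_0)$ for $g\in K$.

With an independent copy $(a_0',a_1')$ of $(a_0,a_1)$, define isometries
\[b_0=\tfrac12\sum_{i,j=0}^1a_ia_j',\qquad b_1=\tfrac12\sum_{i,j=0}^1(-1)^{ij}a_ia_j'.\]
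Fix $g\in K$, and put $k_i=a_i^*\alpha_g(a_i)$ and $k_i'=a_i'^*\alpha_g(a_i')$. Then $b_0^*\alpha_g(b_0)=b_1^*\alpha_g(b_1)$, and
\[b_0^*\alpha_g(b_1)=b_1^*\alpha_g(b_0)=\tfrac14\big(k_0(k_0'+k_1')+k_1(k_0'-k_1')\big).\]
By the Cauchy--Schwarz inequality and the parallelogram law, the last element has norm at most $2^{-1/2}$. (This is Tsirelson's bound \cite{Ts}.)

Finally, take $(n+1)M$ independent copies of $(b_0,b_1)$, split into $n+1$ groups of size $M$. Let $v_i$ be the product of the copies of $b_1$ in the $i$-th group and the copies of $b_0$ in all other groups. Then $v_i^*\alpha_g(v_i)$ does not depend on $i$, and $\|v_i^*\alpha_g(v_j)\|\le2^{-M}$ for $i\ne j$.
\end{proof}

\begin{thm}\label{thm:pi}
If $G$ is exact and $A$ is a separable, $\Oi$-stable $G$-algebra, then $A\rtimes_rG$ is purely infinite.
\end{thm}
\begin{proof}
Let $D\subseteq F(A)$ be the invariant subalgebra generated by the isometries of Lemma~\ref{lma:orbits}. Set $C_n=(A\otimes_{\max}D^{\otimes_{\max}n})\rtimes_rG$ and $C=\varinjlim C_n$, and let $v_i^{(m)}$ be the copy of $v_i$ in the $m$-th factor. Fix $b\in(A\rtimes_rG)_+$ and $\ep>0$, and write $b_t=(b-t)_+$. By Lemma~\ref{lma:F}, it suffices to prove that $2[b_\ep]\le[b]$ in $\Cu(C)$.

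Set $\ep_j=(1-2^{-j})\ep$, $n_0=0$ and $c_0=b$. We construct integers $n_j>n_{j-1}$, positive elements $c_j\in C_{n_j}$, and isometries $t_j$ in the factors $n_{j-1}+1,\dots,n_j$, such that $b_{\ep_j}$ lies in the ideal of $C_{n_j}$ generated by $c_j$, and
\begin{equation}\label{eq:split}
[c_j]+\infty\cdot[t_j^*b_\ep t_j]\le[c_{j-1}].
\end{equation}

Suppose that $c=c_{j-1}$ has been chosen. By Corollary~\ref{cor:isom}, it lies in the ideal of $C$ generated by the elements $v_0^{(m)*}cv_0^{(m)}$ with $m>n_{j-1}$. The condition on $b_{\ep_j}$ therefore holds, for $n_j$ large enough, with
\[c_j=\sum_{n_{j-1}<m\le n_j}c^{1/2}v_0^{(m)}v_0^{(m)*}c^{1/2}.\]
For $i\ge1$, set $X_i=\prod_{n_{j-1}<m\le n_j}v_i^{(m)}$, and let $t_j=X_1$. For $x\in C_{n_{j-1}}$ and $n_{j-1}<m\le n_j$ we have
\[X_i^*xX_{i'}=\delta_{ii'}\,t_j^*xt_j\quad\text{and}\quad X_i^*xv_0^{(m)}=0.\]
Given $x_1,\dots,x_N\in C_{n_{j-1}}$, the elements $c^{1/2}x_iX_iX_i^*x_i^*c^{1/2}$ are thus orthogonal to each other and to $c_j$. All of them lie in $\overline{cCc}$, so
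\[[c_j]+\sum_{i=1}^N[t_j^*x_i^*cx_it_j]\le[c].\]
The $x_i$ may be repeated, and $b_\ep$ is a limit of sums of elements $x^*cx$. This proves \eqref{eq:split}.

The element $z=\sum_j\infty\cdot[t_j^*b_\ep t_j]$ satisfies $2z=z\le[b]$. A second application of Corollary~\ref{cor:isom} gives $[b_\ep]\le z$. Hence $2[b_\ep]\le[b]$.
\end{proof}

\section{Comparison and divisibility from semicircular systems}\label{S.model}

The aim of this section is the following theorem, which requires no regularity of $A$.

\begin{thm}\label{thm:model}
Let $G$ be exact and let $A$ be a separable $G$-algebra. Then the inclusion $A\rtimes_rG\to(A\otimes\cM_1)\rtimes_rG$ is pure. Consequently, $(A\otimes\cM_1^{\otimes\infty})\rtimes_rG$ is pure.
\end{thm}

We fix $G$ and $A$ as in the statement and consider
\[C_0=(A\otimes C(\Omega_1))\rtimes_rG\ \subseteq\ C=(A\otimes\cM_1)\rtimes_rG\ \subseteq\ \tilde C=(A\otimes\cT_1)\rtimes_rG.\]
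Define $C_n\subseteq C$ using only $C(\Omega_1)$ and the $s_{i,g}$ with $i\le n$. Moving creation operators to the left in each word shows that, for $x\in C_n$,
\begin{equation}\label{eq:eta}
\ell_i^*x\ell_j=\delta_{ij}\,\eta(x)\qquad(i,j>n),
\end{equation}
where $\eta(x)\in C_0$ does not depend on $i$. This defines a completely positive contraction $\eta\colon C\to C_0$. For $a\in A\otimes C(\Omega_1)$ we have $\eta(au_g)=a\kappa(e,g)u_g$. Expanding $s_i=\ell_i+\ell_i^*$ gives
\begin{equation}\label{eq:inner}
\eta(x)=\lim_{N\to\infty}\frac1N\sum_{i=1}^Ns_ixs_i\quad(x\in C),\qquad\lim_{N\to\infty}\frac1N\sum_{i=1}^Ns_i^2=1
\end{equation}
in norm. In particular, $\eta$ preserves every ideal of $C$.

\begin{lma}\label{lma:eta}
Let $I$ be an ideal of $C$, set $I_0=I\cap C_0$, and let $b\in(C_0)_+$.
\begin{enumerate}
\item If $\eta(b)\in I$, then $b\in I$.
\item If $(\chi_\lambda)$ is an increasing approximate unit of $I_0$, then $x^*\eta(\chi_\lambda)x\to x^*x$ for all $x\in I_0$.
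\item We have $\tau(\eta(b))=\tau(b)$ for every lower semicontinuous trace $\tau$ on $C$.
\end{enumerate}
\end{lma}
\begin{proof}
Let $\eta_n\colon C_0\to C_0$ be the composition, over $h\in K_n$, of the $n$-th powers of $\Ad(u_h)\circ\eta\circ\Ad(u_h^*)$. These maps commute on $C_0$ and preserve $I_0$. The map $\eta_n$ multiplies the coefficient of $u_g$ by $\prod_{h\in K_n}\kappa(h,gh)^n$. In any nondegenerate representation of $C_0$ on a separable space, $\eta_n(x)$ therefore converges strongly to $E(x)$, where $E$ is associated with $\kappa$ as in Remark~\ref{rem:kernel}.

(1) We have $\eta_n(b)\in I$ for all $n$. Apply Proposition~\ref{prop:noghost} to a representation of $C_0$ with kernel $I_0$.

(2) Since $|\ell_{1,g}-\ell_{1,e}|^2=2(1-\kappa(e,g))$ and $(1-t)t^{2n}\to0$ uniformly on $[0,1]$, we have $\|[\ell_1,\eta_n(x)]\|\to0$ for all $x\in C_0$. Represent $\tilde C$ nondegenerately on a separable space $H$. For $x\in I_0$ and $\xi\in H$ we get
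\[\ell_1E(x)\xi=\lim_n\eta_n(x)\ell_1\xi\in\overline{I_0H}.\]
The map $E$ is bimodular over $A\otimes C(\Omega_1)$ and commutes with each $\Ad(u_g)$. Hence $(E(I_0)H)^\perp$ reduces $C_0$. By Proposition~\ref{prop:noghost}, $I_0$ vanishes on this subspace, so $I_0H\subseteq\overline{E(I_0)H}$. It follows that $\ell_1I_0H\subseteq\overline{I_0H}$. The decreasing net $x^*\ell_1^*(1-\chi_\lambda)\ell_1x$ thus tends to zero at every state of $\tilde C$, and hence in norm by Dini's theorem.

(3) Lower semicontinuity and \eqref{eq:inner} give $\tau(\eta(b))\le\tau(b)$. For the converse, assume that $\tau(\eta(b))<\infty$ and let $I$ be generated by $\eta(b)$. Then $\tau$ is densely finite on $I$, and $b\in I$ by (1). If $\chi$ is a positive contraction in the Pedersen ideal of $I_0$, then $\tau(\chi^{1/2}\,\cdot\,\chi^{1/2})$ is bounded. Therefore
\begin{align*}
\tau(\eta(b))\ge\tau(\chi^{1/2}\eta(b)\chi^{1/2})&=\lim_N\frac1N\sum_{i=1}^N\tau(b^{1/2}s_i\chi s_ib^{1/2})\\
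&\ge\tau(b^{1/2}\eta(\chi)b^{1/2}).
\end{align*}
Now use (2) and lower semicontinuity.
\end{proof}

The next lemma turns an inequality between traces into an element of $C$.

\begin{lma}\label{lma:transport}
Let $a,b\in(C_0)_+$ and $\gamma>0$ satisfy $\tau(a)\le\gamma\tau(b)$ for all lower semicontinuous traces on $C$, and let $\ep>0$. Then there are $L\in\overline{b\tilde Ca}$, $R\in\overline{a\tilde Cb}$ and $X\in\overline{bCa}$ such that $L^*L,R^*R\in C_0$ and
\[\|X-L-R^*\|<\ep,\qquad\|L^*L-a\|<\ep,\qquad R^*R\le(\gamma+\ep)b.\]
Moreover, $L\in\sum_{i\in P}C_0\ell_i\tilde C$ and $R\in\sum_{i\in Q}C_0\ell_i\tilde C$, where $P,Q\subseteq\N$ are disjoint finite sets which may be chosen to avoid any given finite set.
\end{lma}
\begin{proof}
Set $d=\eta(b)$. By Lemma~\ref{lma:eta}, $b$ and $d$ generate the same ideal $I$ of $C$. It contains $a$, as one sees from the trace that is zero on $I$ and infinite elsewhere. Choose positive contractions $\chi,\chi'$ in the Pedersen ideal of $I\cap C_0$ with $\chi'\chi=\chi$ and $\|a^{1/2}\eta(\chi)a^{1/2}-a\|<\ep$. There is $\lambda>0$ with $\lambda\tau(\chi')\le\frac\ep2\tau(d)$ for all $\tau$. By Lemma~\ref{lma:eta}(3), the element
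\[c=\chi^{1/2}\eta(a)\chi^{1/2}+\lambda\chi'\]
satisfies $\tau(c)\le(\gamma+\frac\ep2)\tau(d)$ for all $\tau$.

For $\delta>0$, Theorem~\ref{thm:CP} gives $x_k\in C$ with $\sum x_k^*x_k=(c-\delta)_+$ and $\sum x_kx_k^*\le(\gamma+\frac\ep2)d$. Keep finitely many of them, and set
\[r_k=(d+\delta')^{-1/2}x_k(c+\delta)^{-1/2}\chi^{1/2}.\]
Then $\|\sum r_k\eta(a)r_k^*\|\le\gamma+\frac\ep2$. The support projection of $\chi$ commutes with $c$, and $c\ge\lambda$ under it. So $\sum r_k^*dr_k$ is as close to $\chi$ as we wish, if we first take $\delta$ small, then keep enough terms, and then take $\delta'$ small. After a perturbation, the $r_k$ lie in some $C_n$ and satisfy
\[\Big\|a^{1/2}\eta\Big(\sum_kr_k^*\eta(b)r_k\Big)a^{1/2}-a\Big\|<\ep,\qquad\Big\|\sum_kr_k\eta(a)r_k^*\Big\|\le\gamma+\ep.\]
Replacing each $r_k$ by $M$ copies of $M^{-1/2}r_k$, we can also make $\max_k\|r_k\|$ arbitrarily small.

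Choose distinct indices $i_k,j_k>n$ outside the given finite set, and define
\[X=b^{1/2}\sum_ks_{i_k}r_ks_{j_k}a^{1/2},\]
\[L=b^{1/2}\sum_k\ell_{i_k}r_k\ell_{j_k}a^{1/2},\qquad R=a^{1/2}\sum_k\ell_{j_k}r_k^*\ell_{i_k}b^{1/2}.\]
By \eqref{eq:eta},
\[L^*L=a^{1/2}\eta\Big(\sum_kr_k^*\eta(b)r_k\Big)a^{1/2},\qquad R^*R=b^{1/2}\eta\Big(\sum_kr_k\eta(a)r_k^*\Big)b^{1/2},\]
and $X-L-R^*=b^{1/2}\big(\sum_k\ell_{i_k}r_k\ell_{j_k}^*\big)a^{1/2}$. The last sum has norm $\max_k\|r_k\|$.
\end{proof}

By \eqref{eq:eta}, elements $T,T'$ obtained from disjoint index sets satisfy $T^*C_0T'=0$, and in particular $T^*T'=0$. We use disjoint index sets in all applications of the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:model}]
The second assertion follows from the first, applied to the algebras $A\otimes\cM_1^{\otimes n}$, and Lemma~\ref{lma:transfer}. For the first, replace $A$ by $A\otimes\mathcal{K}$, so that Cuntz classes are represented by positive contractions in $A\rtimes_rG$.

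\emph{Comparison.} Suppose that $(k+1)[a]\le k[b]$, and let $a_0=(a-\delta)_+$ for some $\delta>0$. Choose a positive contraction $a_1\in C^*(a)$ with $a_1a_0=a_0$ and $[a_1]\ll[a]$. There is $\delta'>0$ with $(k+1)[a_1]\le k[(b-\delta')_+]$. Let $b_1\in C^*(b)$ be a positive contraction acting as a unit on $(b-\delta')_+$. Then $\tau(a_1)\le\gamma\tau(b_1)$ for all $\tau$, where $\gamma=k/(k+1)$.

Apply Lemma~\ref{lma:transport} to $a_1$ and $b_1$. For every vector $\xi$ in the range of $a_0$, in a faithful representation of $\tilde C$,
\[\|X\xi\|\ge\big(\sqrt{1-\ep}-\sqrt{\gamma+\ep}-\ep\big)\|\xi\|.\]
For small $\ep$ the constant is positive, so $a_0X^*Xa_0$ dominates a positive multiple of $a_0^2$. Hence $a_0\precsim X^*X\sim XX^*\precsim b$. As $\delta$ is arbitrary, $a\precsim b$ in $C$.

\emph{Divisibility.} We claim that for $b\in(C_0)_+$ and $\ep>0$ there is $T\in\overline{b\tilde Cb}$, built from any prescribed tail of indices, with
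\begin{equation}\label{eq:T}
\|T^*T-b\|<\ep\quad\text{and}\quad\mathrm{dist}(T+T^*,C)<\ep.
\end{equation}
Apply Lemma~\ref{lma:transport} with $a=b$ and $\gamma=1$, and set $T_1=(L+R)/\sqrt2$. Then $T_1^*T_1=\frac12(L^*L+R^*R)\in C_0$. Up to arbitrarily small errors in norm, $T_1+T_1^*$ lies in $C$ and $b/2\le T_1^*T_1\le b$. Thus $b-T_1^*T_1$ is arbitrarily close to its positive part, which lies in $\overline{bC_0b}$ and has norm at most $\frac23\|b\|$. Repeat the construction with this positive part. After finitely many steps, the sum of the resulting elements satisfies \eqref{eq:T}.

Now let $a\in C_0$ be a positive contraction and let $0<\ep<1$. Write $a=\sum_{j=1}^mf_j(a)$, where $f_j\in C_0(0,1]$ is positive and supported within $\ep$ of a point $t_j$. For $i\in\N$, take $T_{ij}$ as in \eqref{eq:T} for $f_j(a)$ and $\ep/m$, and set $T_i=\sum_jT_{ij}$. Then
\[\|T_i^*T_{i'}-\delta_{ii'}a\|<\ep\quad\text{and}\quad\mathrm{dist}(T_i+T_i^*,C)<\ep.\]
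Furthermore,
\[[a,T_i]=\sum_j(a-t_j)T_{ij}-\sum_jT_{ij}(a-t_j).\]
In each sum the terms have orthogonal ranges, so each sum has norm at most $\sqrt{2\ep}$.

Letting $\ep\to0$, we obtain $T_i\in\tilde C_\cU$ that commute with $a$ and satisfy $T_i^*T_{i'}=\delta_{ii'}a$ and $T_i+T_i^*\in C_\cU$. Their polar parts are isometries on the support of $a$, have orthogonal ranges, and commute with $a$. They define a representation of $\cS$, and multiplying it by $a$ gives an order zero map $\cS\to C_\cU$ with $1\mapsto a$. Since $\cZ\subseteq\cS$, there is $z\in\Cu(C_\cU)$ with $kz\le[a]\le(k+1)z$. Lemma~\ref{lma:transfer} finishes the proof.
\end{proof}

\section{Semicircular systems in the central sequence algebra}\label{S.exist}

In this section, $A$ is a nonzero, separable, nuclear, $\cZ$-stable $G$-algebra, and $F=F(A)$. Exactness of $G$ is not used.

\subsection{The tracial construction}

Let $J\subseteq F_\cU$ be the ideal of sequences $(x_n)$ with $\lim_{n\to\cU}\sup_{\tau\in T(F)}\tau(x_n^*x_n)=0$, and set $F^\cU=F_\cU/J$. If $F$ has no tracial states, then $J=F_\cU$ and the next statement is vacuous.

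\begin{prop}\label{prop:CLT}
There is a unital equivariant homomorphism $\cM_1\to F^\cU$.
\end{prop}
\begin{proof}
Fix $p\in\N$ and a finite symmetric set $K\subseteq G$ containing $e$. Implicit constants depend only on $p$ and $K$. Let $n$ be large, and set $q=n^{-2/5}$ and $N=n^2$.

The tracial ultrapower of $\cZ$ contains $M_2$ unitally. Independent copies of $\cZ$ in $F$ therefore yield commuting invariant subalgebras $D_1,\dots,D_n\subseteq F^\cU$, each containing a unital copy of $M_2$. In the $m$-th copy, choose self-adjoint unitaries $x_m,y_m$ such that $x_m$, $y_m$ and $x_my_mx_my_m$ have trace zero. Let $\Lambda_m$ be the list of the $2|K|$ \emph{letters} $\alpha_g(x_m)$ and $\alpha_g(y_m)$, for $g\in K$.

A \emph{random word} is a product $z_1\cdots z_n$ with independent factors, where $z_m$ equals each letter of $\Lambda_m$ with probability $q$, and equals $1$ otherwise. Take independent random words $w_{i,r}$, for $i\le p$ and $r\le N$, and set
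\[S_i=N^{-1/2}\sum_{r=1}^Nw_{i,r}.\]

Let $\tau$ be an extreme trace on $C^*(D_1,\dots,D_n)$. It is multiplicative across the $D_m$. Define
\[\delta_m(g,h)=\tfrac12\sum_{z\in\Lambda_m}\|\alpha_g(z)-\alpha_h(z)\|_{2,\tau}^2,\qquad k(g,h)=\exp\Big(-q\sum_m\delta_m(g,h)\Big).\]
Then $k\in\Omega_1$ by Schoenberg's theorem. We claim that, with probability tending to $1$ as $n\to\infty$,
\begin{equation}\label{eq:CLT}
\tau\big(\alpha_{g_1}(S_{i_1})\cdots\alpha_{g_l}(S_{i_l})\big)=\tau_k(s_{i_1,g_1}\cdots s_{i_l,g_l})+o(1)
\end{equation}
for all $l\le p$ and $g_1,\dots,g_l\in K$, uniformly in $\tau$.

\emph{Reduction to pairings.} Outside an event of probability $O(N^p(1-q/2)^n)$, the following holds: among any $p$ or fewer of the sampled words, each has a position at which it alone has a letter. Translates of letters have trace zero. So in the expansion of the left side of \eqref{eq:CLT}, every term in which some word occurs exactly once vanishes. The remaining terms in which some word occurs at least three times contribute $O(N^{-1/2})$ in total. We are left with $\sum_\pi U_\pi$. Here $\pi$ runs over the pairings that match equal indices $i$, and $U_\pi$ collects the terms in which distinct pairs carry distinct words.

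\emph{Concentration.} Apart from the sample, $U_\pi$ depends only on the traces of products of at most $p$ translated letters from a single $\Lambda_m$. These are $O(n)$ numbers in the unit disc. Regard them as free parameters. Then $U_\pi$ is $n$-Lipschitz in them for the maximum norm, and the parameter space has an $n^{-2}$-net of size $e^{O(n\log n)}$. Changing one sampled word changes $U_\pi$ by $O(1/N)$. By McDiarmid's inequality, for fixed parameters, $U_\pi$ deviates from its mean by more than $n^{-1/4}$ with probability $O(e^{-cn^{3/2}})$, for some $c>0$. A union bound over the net allows us to replace $U_\pi$ by its mean, uniformly in $\tau$.

\emph{The mean.} The mean of $U_\pi$ is $(1+o(1))\prod_m\phi_m$, where $\phi_m$ is the expected trace of the factor in $D_m$. Let $\delta_m$ be the sum of $\delta_m(g_a,g_b)$ over $\{a,b\}\in\pi$. We sort the outcomes at position $m$ by the number of pairs that carry a letter there.

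Outcomes with exactly one such pair contribute $q\delta_m+O(q^2\delta_m)$ to $1-\phi_m$. Outcomes with at least three contribute $O(q^3)$. If there are exactly two, we replace the second translate of each letter by the first. This changes the trace by $O(\delta_m^{1/2})$. The resulting trace is $1$ if the two pairs do not cross. If they cross, it is $\tau(zz'zz')\in[-1,1]$, where $z,z'$ are the translated letters, and one of the outcomes has $z=x_m$ and $z'=y_m$. Hence
\[\phi_m=1-q\delta_m-q^2\beta_m+O(q^2\delta_m^{1/2}+q^3),\]
where $\beta_m=0$ if $\pi$ is noncrossing, and $1\le\beta_m=O(1)$ otherwise. With $\Delta=q\sum_m\delta_m$, the Cauchy--Schwarz inequality gives
\[\prod_m\phi_m=\exp\Big(-\Delta-q^2\sum_m\beta_m+O\big(n^{-1/10}\Delta^{1/2}+n^{-1/5}\big)\Big).\]
Since $q^2n\to\infty$, this is $o(1)$ if $\pi$ has a crossing. Otherwise it is $e^{-\Delta}+o(1)$, and $e^{-\Delta}=\prod_{\{a,b\}\in\pi}k(g_a,g_b)$. Both estimates are uniform in $\Delta\ge0$. Comparing with \eqref{eq:wick} proves \eqref{eq:CLT}.

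\emph{Conclusion.} Let $p\to\infty$, let $K$ exhaust $G$, and choose samples for which the error in \eqref{eq:CLT} tends to zero. The moments of $S_i$ converge to the semicircular moments, uniformly over all traces. Truncating $S_i$ to $[-2,2]$ by functional calculus therefore changes it by $o(1)$ in every tracial $L^r$-norm with $r<\infty$. By H\"older's inequality, \eqref{eq:CLT} persists after truncation.

A diagonal argument now gives self-adjoint elements $S_i\in F^\cU$ such that $\tau(Q(\alpha_g(S_i)))\le\|Q(s_{i,g})\|$ for every self-adjoint polynomial $Q$ and every limit trace $\tau$. Limit traces are jointly faithful, so taking $Q=(P^*P)^r$ with $r\to\infty$ yields $\|P(\alpha_g(S_i))\|\le\|P(s_{i,g})\|$ for all polynomials $P$. Finally, the $s_{i,g}$ generate $\cM_1$, because $\kappa(g,h)=\lim_N\frac1N\sum_{i\le N}s_{i,g}s_{i,h}$.
\end{proof}

\begin{lma}\label{lma:block}
There are a unital equivariant homomorphism $\theta\colon\cM\to F$ and elements $v_1,v_2,\dots\in F$ with $v_i^*v_j=\delta_{ij}f$, where $f=1-\theta(\kappa(e,e))$.
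\end{lma}
\begin{proof}
By Lemma~\ref{lma:F}(2), we may work in $F_\cU$. Let $D\subseteq F_\cU$ be a separable, unital, invariant subalgebra that maps onto the image of $\cM_1$ in $F^\cU$. Approximately invariant, quasicentral approximate units and a diagonal argument give an invariant positive contraction $f\in J\cap D'$ that acts as a unit on $D\cap J$; compare \cite[Proposition~4.6]{KR}. Lifting to $D$ and multiplying by $1-f$ is then a well-defined equivariant order zero map $\cM_1\to F_\cU$. It induces a unital homomorphism on the unitization of $C_0(0,1]\otimes\cM_1$. The assignments $\kappa\mapsto t\kappa$ and $\ell_{i,g}\mapsto t^{1/2}\ell_{i,g}$, where $t$ is the coordinate of $(0,1]$, map $\cM$ into this unitization. Let $\theta$ be the composition.

Represent $f$ by positive contractions $f_n\in F$ with $\tau(f_n)\le\ep_n$ for all $\tau\in T(F)$, where $\ep_n>0$ and $\ep_n\to0$ along $\cU$. Then $\tau(f_n)\le\tau(\ep_n1)$ for all lower semicontinuous traces on $F$. By Theorem~\ref{thm:CP}, there are finitely many $x_k\in F$ with $\|f_n-\sum x_k^*x_k\|\le\ep_n$ and $\|\sum x_kx_k^*\|\le\ep_n$.

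Since $\cS\subseteq\cZ_\cU$ is exact, Lemma~\ref{lma:F} provides a copy of $\cS$ in $F$ which commutes with the $x_k$, with multiplication continuous for the minimal norm. Reindex its generators by pairs. By \eqref{eq:row}, the elements $v_{i,n}=\sum_kx_ks_{(i,k)}$ satisfy $\|v_{i,n}^*v_{j,n}-\delta_{ij}f_n\|=O(\ep_n^{1/2})$. Set $v_i=(v_{i,n})_n$.
\end{proof}

\subsection{An \texorpdfstring{$\Oi$}{O-infinity}-stable ideal containing the error}

The elements $v_i$ of Lemma~\ref{lma:block} need not commute with $\theta(\cM)$. We correct this by spreading the semicircular system over many independent copies, so that no single copy has much influence on it.

\begin{prop}\label{prop:spread}
There are a unital equivariant homomorphism $\theta\colon\cM\to F$, an invariant positive contraction $t\in F$, and elements $V_i^{(j)}\in F$, for $i,j\in\N$, such that:
\begin{enumerate}
\item $t$ commutes with $\theta(\cM)$, and $(1-t)(1-\theta(\kappa(e,e)))=0$;
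\item $V_i^{(j)*}V_{i'}^{(j)}=\delta_{ii'}\,t$;
\item $V_i^{(j)}$ commutes with $t$, with $\theta(\cM)$, and with $\alpha_g(V_{i'}^{(j')})$ and its adjoint, for all $g$, all $i'$ and all $j'<j$.
\end{enumerate}
\end{prop}
\begin{proof}
For each $n\ge2$ we construct a solution up to errors that vanish as $n\to\infty$. This suffices by Lemma~\ref{lma:F}(2). Implicit constants are absolute.

Let $m$ run over the edges of the complete graph on $\{1,\dots,n\}$. Take independent copies $(\theta_m,f_m,(v_{m,p})_p)$ of the data in Lemma~\ref{lma:block}, generating invariant subalgebras $D_m$. By Lemma~\ref{lma:F}(3), we may assume that the $\theta_m$ combine to a homomorphism $\Theta\colon\bigotimes_m\cM\to F$. Set
\[\nu=\sum_mf_m,\qquad\psi=\max(\nu,\sqrt n)^{-1/2},\qquad t=\nu\psi^2=\min(1,\nu/\sqrt n).\]
These elements, and the $f_m$, are invariant and central in the range of $\Theta$.

\emph{The semicircular system.} Let $M=4^nn^2$, index the generators of $\cT$ by triples, and define in $\bigotimes_m\cT$
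\[L_i=\frac1{\sqrt{nM}}\sum_{a=1}^n\sum_{r=1}^M\bigotimes_{m\ni a}\ell_{(i,a,r)},\qquad S_i=\frac1{\sqrt{nM}}\sum_{a=1}^n\sum_{r=1}^M\bigotimes_{m\ni a}s_{(i,a,r)}.\]
Any two vertices lie on a common edge, so
\[\alpha_g(L_i)^*\alpha_h(L_{i'})=\delta_{ii'}\,k(g,h),\quad\text{where}\quad k(g,h)=\frac1n\sum_{a=1}^n\bigotimes_{m\ni a}\kappa(g,h).\]
Thus $\ell_{i,g}\mapsto\alpha_g(L_i)$ and $\kappa\mapsto k$ define an equivariant homomorphism on $\cT$.

Expand each $s$ in $S_i$ as $\ell+\ell^*$. For a fixed vertex and a fixed pattern containing both an $\ell$ and an $\ell^*$, the sum over $r$ is the product of a contractive row and a contractive column. Hence $\|S_i-L_i-L_i^*\|\le n^{-1/2}$, and the part of $S_i$ belonging to one vertex has norm at most $3n^{-1/2}$. In the limit, $s_{i,g}\mapsto\Theta(\alpha_g(S_i))$ and $\kappa\mapsto\Theta(k)$ therefore define $\theta$. We have $1-\Theta(k(e,e))\le2\nu/n$, while $1-t$ is supported where $\nu\le\sqrt n$. This gives (1).

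\emph{The elements $V_i^{(j)}$.} Let $P$ be large, and set $x_{m,p}=P^{-1/2}v_{m,p}$ for $p\le P$. Let $\mathbf{x}$ be the column formed by the $x_{m,p}$. Then
\[\sum_px_{m,p}^*x_{m,p}=f_m,\qquad\mathbf{x}^*\mathbf{x}=\nu,\qquad\Big\|\sum_{m,p}x_{m,p}x_{m,p}^*\Big\|\le\frac{n^2}P.\]
From now on we suppress norm errors that vanish as $P\to\infty$ with $n$ fixed.

Using Lemma~\ref{lma:F}(3), choose copies $\cS^{(1)},\cS^{(2)},\dots$ of $\cS$ in $F$, one after the other. We require $\cS^{(j)}$ to commute with the $D_m$ and with all translates of the earlier copies, with multiplication continuous for the minimal norm. Define
\[y_{i,m}^{(j)}=\sum_px_{m,p}\,s^{(j)}_{(i,m,p)},\qquad V_i^{(j)}=\sum_my_{i,m}^{(j)}\psi.\]
By \eqref{eq:row}, $y_{i,m}^{(j)*}y_{i',m'}^{(j)}=\delta_{ii'}\delta_{mm'}f_m$, which gives (2). Let $z$ be one of the elements
\[t,\quad\Theta(k(g,h)),\quad\Theta(\alpha_g(S_{i'})),\quad\alpha_g(V_{i'}^{(j')}),\quad\alpha_g(V_{i'}^{(j')})^*\qquad(j'<j).\]
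Again by \eqref{eq:row}, $\|[V_i^{(j)},z]\|$ equals the norm of the column $[\mathbf{x}\psi,z]$ of commutators. It remains to show that this norm tends to zero.

Suppose first that $z$ is of one of the first three kinds. Each edge meets only two vertices, and $t$ is an $n^{-1/2}$-Lipschitz function of $\nu$. So for each $m$ we can write $z=z'+z''$, where $z'$ commutes with $D_m$, $z''$ commutes with $f_m$, and $\|z''\|=O(n^{-1/2})$. It follows that $\sum_p|[x_{m,p},z]|^2\le O(1/n)f_m$. Since $z$ commutes with $\psi$ and $\nu\psi^2\le1$, we obtain $\|[\mathbf{x}\psi,z]\|=O(n^{-1/2})$.

In the remaining cases, $z$ is $w\psi$ or $\psi w^*$, where $w=\sum_my_m$ and $y_m=\alpha_g(y_{i',m}^{(j')})$. The element $y_m$ commutes with $D_{m'}$ for $m'\ne m$, and
\[\sum_p|[x_{m,p},y_m]|^2\le4f_m,\qquad\sum_p|[x_{m,p},y_m^*]|^2\le2f_m+2y_my_m^*.\]
Since $\sum_my_my_m^*\le1$, both $|[\mathbf{x},w]|^2$ and $|[\mathbf{x},w^*]|^2$ are at most $4\nu+2$. Also $w^*w=\nu$.

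Let $Q_r$ be the spectral projection of $\nu$ for $[r,r+1)$, where $r=0,1,\dots$. The elements $x_{m,p}$ and $y_m$ commute with $\nu-f_m$. Hence $\mathbf{x}$, $w$ and $w^*$ are tridiagonal with respect to $(Q_r)$. On the range of $Q_r$, each of $\mathbf{x}$, $w$, $w^*$, $[\mathbf{x},w]$ and $[\mathbf{x},w^*]$ has norm $O(\sqrt{r+1})$. On the ranges of $Q_{r-2},\dots,Q_{r+2}$, we have $\psi=\psi_r(1+O(n^{-1/2}))$, where $\psi_r=\max(r,\sqrt n)^{-1/2}$. Consequently,
\[\|[\mathbf{x}\psi,z]Q_r\|\le\psi_r^2\,O\big(\sqrt{r+1}+(r+1)n^{-1/2}\big)=O(n^{-1/4}).\]
The operator $[\mathbf{x}\psi,z]$ has at most five nonzero diagonals, so its norm is $O(n^{-1/4})$ as well. This proves (3).
\end{proof}

\begin{thm}\label{thm:extension}
There are a separable, unital, invariant subalgebra $D\subseteq F$ and an invariant ideal $I\subseteq D$ such that $I$ is $\Oi$-stable and $D/I$ is an equivariant quotient of $\cM_1^{\otimes\infty}$.
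\end{thm}
\begin{proof}
Take a sequence of independent copies of the data in Proposition~\ref{prop:spread}, with homomorphisms $\theta_l$ and contractions $t_l$. By Lemma~\ref{lma:F}(3), we may assume that the $\theta_l$ combine to a homomorphism on $\cM^{\otimes\infty}$. Let $D$ be the invariant algebra generated by all these data. Each $t_l$ is invariant and central in $D$. Let $I$ be the ideal that they generate.

In the $l$-th copy, the elements $V_i^{(j)}t_l^{-1/2}$, for $i\in\N$, are isometries with orthogonal ranges in the multiplier algebra of $\overline{t_lD}$. They are asymptotically central as $j\to\infty$. Thus $\overline{t_lD}$ is $\Oi$-stable. So is $I$, since $\Oi$-stability passes to quotients, extensions and inductive limits \cite{TW}.

All the elements $V_i^{(j)}$ and $1-\theta_l(\kappa(e,e))$ lie in $I$. Hence $D/I$ is a quotient of $\cM^{\otimes\infty}$ in which the central elements $1-\kappa(e,e)$ of all factors vanish. The quotient of $\cM^{\otimes\infty}$ by these central elements embeds in the corresponding quotient of $\cT^{\otimes\infty}$, which is $\cT_1^{\otimes\infty}$. It therefore equals $\cM_1^{\otimes\infty}$.
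\end{proof}

\section{Pureness of crossed products}\label{S.main}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
If $G$ is exact and $A$ is a separable, nuclear, $\cZ$-stable $G$-algebra, then $A\rtimes_rG$ is pure.
\end{thm}
\begin{proof}
Take $I\subseteq D\subseteq F(A)$ as in Theorem~\ref{thm:extension}. Since $A$ is nuclear and $G$ is exact, the sequence
\[0\to(A\otimes I)\rtimes_rG\to(A\otimes D)\rtimes_rG\to(A\otimes(D/I))\rtimes_rG\to0\]
is exact. The ideal is purely infinite by Theorem~\ref{thm:pi}, and hence pure. The last algebra is a quotient of $(A\otimes\cM_1^{\otimes\infty})\rtimes_rG$, which is pure by Theorem~\ref{thm:model}. By Theorem~\ref{thm:PTV}, the middle algebra is pure. By Lemma~\ref{lma:F}(1), the diagonal embedding of $A\rtimes_rG$ in its ultrapower factors through this algebra, so it is a pure homomorphism. Lemma~\ref{lma:transfer} now gives the result.
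\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Almost unperforation is equivalent to strict comparison by lower semicontinuous $2$-quasitraces \cite[Proposition~6.2]{ERS}. Since $B$ is exact, these are traces \cite{H,BK}. Every trace on $B$ restricts to an invariant trace on $A$. This proves (1). Quotients of $B$ are pure, and simple, separable, nuclear, pure $C^*$-algebras are $\cZ$-stable by \cite{EHSSTW}. This proves (2).
\end{proof}

\subsection{Full crossed products and non-exact groups}

A $C^*$-algebra $B$ is not pure if it contains a projection $q$ such that $qBq$ has a character. Indeed, $q$ then has rank one in some representation, which rules out $2z\le[q]\le3z$. Part (2) below adapts the ghost projections of \cite{HLS}.

\begin{prop}\label{prop:sharp}
\leavevmode
\begin{enumerate}
\item Every countable nonamenable group has an action on $\Oi$ whose full crossed product is not pure.
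\item There is an action of a finitely generated group on a separable, unital, nuclear, $\Oi$-stable $C^*$-algebra whose reduced crossed product is not pure.
\end{enumerate}
\end{prop}
\begin{proof}
Represent $\Oi$ by creation operators on the full Fock space $\mathcal{F}$ of $\ell^2(G\times\N)$, with vacuum vector $\zeta_0$. Left translation induces a unitary representation $U$ of $G$ on $\mathcal{F}$, which implements an action on $\Oi$. It fixes $\zeta_0$ and permutes the other standard basis vectors freely.

(1) By nonamenability, some self-adjoint average of the $U_g$ has norm less than $1$ on $\zeta_0^\perp$. Its powers converge to the projection onto $\mathbb{C}\zeta_0$. Thus the full crossed product has a quotient that is not pure.

(2) By \cite{Os}, there is a finitely generated group $G$ whose Cayley graph contains a sequence of expander graphs $X_n$. After translating them, we may assume that $X_n$ and $X_m$ are at distance at least $n+m$ for $n\ne m$. Let $\xi_n$ be the normalized indicator function of $X_n$. By the spectral gap, the projection $q$ onto the closed span of the $\xi_n$ belongs to $\ell^\infty(G)\rtimes_rG\subseteq\mathcal{B}(\ell^2(G))$. Choose a separable, unital, invariant subalgebra $A_0\subseteq\ell^\infty(G)$ with $q\in A_0\rtimes_rG$.

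By Fell's absorption principle, $B=(A_0\otimes\Oi)\rtimes_rG$ acts on $\ell^2(G)\otimes\mathcal{F}$, with $u_g=\lambda_g\otimes U_g$. We claim that
\begin{equation}\label{eq:ghost}
\mathrm{dist}\big(qx(\xi_n\otimes\zeta_0),\ \mathbb{C}(\xi_n\otimes\zeta_0)\big)\to0\quad\text{for all }x\in B.
\end{equation}
By linearity and density, we may assume that $x(\xi_n\otimes\zeta_0)=f\lambda_g\xi_n\otimes\zeta$, where $f\in A_0$ and $\zeta$ is a standard basis vector. For large $n$, the set $gX_n$ meets no $X_m$ with $m\ne n$. This settles the case $\zeta=\zeta_0$. If $\zeta\ne\zeta_0$, the compression of $q$ to $\ell^2(G)\otimes\zeta$ is its diagonal $\sum_m|X_m|^{-1}1_{X_m}$. Hence $\|qx(\xi_n\otimes\zeta_0)\|^2\le\|f\|^2/|X_n|$ for large $n$, which proves \eqref{eq:ghost}.

It follows that any weak$^*$ limit point of the vector states of $\xi_n\otimes\zeta_0$ restricts to a character on $qBq$. So $B$ is not pure.
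\end{proof}

\end{document}
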